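\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\hb}{\bar h}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Instantaneous wetting under thermal noise]{Instantaneous wetting for the
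thin-film equation with thermal noise, with and without slip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the one-dimensional thin-film equation driven by space-time white noise, we
prove that the transition semigroup is ultracontractive for mobility exponents
$n<10/3$. This range contains the no-slip case $n=3$. At every positive time, the
law of the film has a density with respect to the Gibbs measure which is bounded
independently of the initial law and of the slip length. Hence a droplet covers
the whole substrate instantaneously, however thin its precursor film is, and the
pinning known as the no-slip paradox does not survive thermal noise. We also
obtain a logarithmic Sobolev inequality, uniform exponential convergence to
equilibrium, and a spectral gap for all $n<4$. For mobilities $u^n$ with $n<3/2$,
and for all $n<2$ if the mobility grows at most linearly, we construct solutions
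with arbitrary nonnegative initial data. They propagate with infinite speed. The
main step is a superlinear bound of the dissipation from below by the relative
entropy. It combines an infinitesimal Pr\'ekopa--Leindler inequality with
estimates for discrete slopes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the spreading of droplets under the thin-film
equation with thermal noise,
\begin{equation}\label{eq:stfe}
 du=-(m(u)u_{xxx})_x\,dt+\big(\sqrt{2m(u)}\,dW\big)_x
 \qquad\text{on }\cO=(0,1),
\end{equation}
subject to no-flux and Neumann boundary conditions. Here $W$ is a cylindrical
Wiener process, so the noise is white in space and time, as in the physical
derivations \cite{DMS,GMR}. The mobility behaves like $u^n$ for small $u$. The
no-slip condition gives $m(u)=u^3$, Navier slip gives $m(u)=u^3+bu^2$, and
Hele-Shaw flow gives $m(u)=u$.

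Without noise and without slip, moving a contact line would require infinite
dissipation. This is the no-slip paradox of Huh and Scriven \cite{HS}. With slip,
droplets spread at finite speed \cite{Bernis}, and the time needed to cover a
given distance diverges like $\log(1/b)$ as $b\to0$, see \cite{GO,DM}. For
spatially colored noise and $n\in(2,3)$, Gr\"un and Klein \cite{GK1,GK2,GK3}
construct compactly supported solutions to a class of stochastic thin-film
equations with an additional porous-medium term, and they show that the speed of
propagation remains finite.

We prove that thermal noise has a different effect. Let $\mu$ be the Gibbs
measure of the surface-tension energy. In the no-slip case, our main estimate
reads
\begin{equation}\label{eq:intro}
 \operatorname{Law}(u(t))\le \exp\big(C_\varepsilon t^{-2-\varepsilon}\big)\,\mu
 \qquad\text{for }0<t\le1,\ \varepsilon>0 .
\end{equation}
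It holds for \emph{every} initial law which is absolutely continuous with respect
to $\mu$, and with the same constant for all slip lengths $b\geq0$. Such initial
laws may be concentrated arbitrarily close to a compactly supported droplet,
whereas $\mu$ is carried by strictly positive profiles. So the dry part of the
substrate is wetted at once, and the time needed to reach equilibrium stays
bounded when precursor thickness and slip length tend to zero. For smaller
mobility exponents, we pass to the limit and obtain solutions which start from
the droplet itself.

The mechanism is entropic repulsion \cite{Hel}. Heuristically, a fluctuating film
of local mean height $\varrho\ll1$ has a free energy density of order
$\varrho^{-2}$. This suggests the fast-diffusion equation
$\varrho_t=c(\varrho^{n-4}\varrho_x)_x$ for thin regions, and hence a precursor
film of thickness $t^{1/(4-n)}$ and a relative entropy of order $t^{-2/(4-n)}$.
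For $4/3\le n\le3$, our bounds match this prediction up to an arbitrarily small
loss in the exponent. The heuristics play no role in the proofs.

The deterministic existence theory goes back to \cite{BF,BBD}. Remedies for the
no-slip paradox other than slip include singular potentials \cite{DG} and
shear-thinning rheology \cite{GLN}. For colored noise, martingale solutions have
been constructed in \cite{FG,GG,DGGG,DGGS,GK1}, among others. With white noise,
\eqref{eq:stfe} is a singular SPDE. Gess, Gvalani, Kunick, and Otto \cite{GGKO}
introduced the Gibbs measure together with a consistent discretization, and
Gvalani and Tempelmayr \cite{GT} derived stochastic estimates in a nondegenerate
setting. The work closest to ours is that of Gess, Otto, and Sauerbrey
\cite{GOS}. They construct the dynamics as the diffusion process of a Dirichlet
form, and we adopt their solution concept. They explicitly leave aside initial
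data with a contact line. For constant mobility with reflection at zero, see
\cite{DZ}; ergodicity for related Cahn--Hilliard equations is studied in
\cite{GX}. To our knowledge, no spectral gap, no estimate uniform in the initial
law, and no solution with a contact line at time zero was available for
\eqref{eq:stfe} with degenerate mobility.

Mathematically, the difficulty is that $\mu$ is log-concave while the metric of
the dynamics degenerates. We know of no curvature bound for it, and for $n\geq 3$
the resistance $\int_\cO h^{-n}dx$ of a profile $h$ has infinite mean even in
equilibrium. We proceed in three steps. First, we bound the force which the
substrate exerts on the film, and this force in turn bounds the resistance. The
two bounds close for $n<4$. Secondly, we show that a law of given dissipation
lives essentially on profiles with controlled discrete slopes. This rules out
that its entropy is stored in steep droplets. Thirdly, we bound the entropy by
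lifting these profiles slightly.

Several ingredients are borrowed. Entropy bounds were derived from the
Pr\'ekopa--Leindler inequality by Bobkov and Ledoux \cite{BL}. Contact terms in
integration by parts formulas go back to Zambotti \cite{Zam}. The combination of
a Hardy-type estimate with a local inequality follows the pattern of \cite{CGWW},
and the passage from a Nash-type inequality to ultracontractivity is classical
\cite{Cou}. Our slope estimate is a discrete relative of the Bernis inequalities
\cite{BernisIneq}.

The paper is organized as follows. Section~\ref{sec:prelim} contains the
assumptions and the facts which we quote. Solution concept and main results are
stated in Section~\ref{sec:main}. Section~\ref{sec:apriori} carries out the three
steps above and ends with the entropy-dissipation inequality. The theorems are
proved in Section~\ref{sec:proofs}. Two lemmas on Gaussian measures are deferred
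to the appendix.

\medskip\noindent{\bf Notation.}
We write $\cl(t):=\min\{1,\max\{t,0\}\}$. The Lebesgue measure of $A\subset\cO$
is $|A|$. By $\cP$ we denote the compact space of probability measures on $[0,1]$
with the weak topology; on $\cP$ this is also the topology of $H^1(\cO)^*$.
Nonnegative profiles of unit mass are regarded as elements of $\cP$. The symbol
$\lesssim$ hides constants which depend only on $n$ and $c_0$ from (H1) below.

\section{Preliminaries on the Gibbs measure and the Dirichlet form}
\label{sec:prelim}

As in \cite{GOS}, mass and temperature are normalized to one. Our assumptions are
the following.
\begin{itemize}
\item[(H1)] The mobility $m:(0,\infty)\to(0,\infty)$ is continuous, and
$m(s)\ge c_0\min\{s,1\}^n$ for some $c_0>0$ and $n\in[4/3,4)$.
\item[(H2)] We have $m(s)\le C_0\max\{s,1\}^{\bar n}$ for some $C_0>0$ and
$\bar n\ge1$.
\end{itemize}
Mobilities with a smaller exponent at zero satisfy (H1) with $n=4/3$. We set
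\begin{equation}\label{eq:a}
 a:=\begin{cases}6-n&\text{if }n\le3,\\ 12-3n&\text{if }n\ge3,\end{cases}
 \qquad\text{so that }0<a\le\tfrac{14}3 .
\end{equation}

Let $\cX:=\{h\in C([0,1]):\int_\cO h\,dx=1\}$, with the supremum norm. Let
$\gamma$ be the law on $\cX$ of $1+B-\int_\cO B\,dx$, where $B$ is a Brownian
motion. Its Cameron--Martin space $H$ consists of the mean-free functions in
$H^1(\cO)$, with norm $\|v\|_H=\|v_x\|_{L^2}$. For $v\in H$, we write
$\langle h,v\rangle:=\int_\cO v_x\,dh$ for the Wiener integral. The Gibbs measure
is
\[
 \mu:=Z^{-1}\one_{\cM}\,\gamma,\qquad \cM:=\{h\in\cX:h\ge0\},\qquad
 Z:=\gamma(\cM)>0 .
\]
We use the following standard facts, see \cite{Bog,Bor,BrL,FU}.
\begin{itemize}
\item[(G1)] If $v\in H\setminus\{0\}$, then $h=h^\perp+\xi v$, where $\xi$ has
law $N(0,\|v\|_H^{-2})$ and is independent of $h^\perp$. Hence
$\int\partial_v\Psi\,d\gamma=\int\Psi\,\langle h,v\rangle\,d\gamma$ whenever
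$\Psi$ is a bounded Lipschitz function, or the product of such a function with a
continuous linear functional.
\item[(G2)] (Pr\'ekopa--Leindler.) Let $s\in(0,1)$. If nonnegative Borel
functions satisfy $U((1-s)h+sy)\ge U_0(h)^{1-s}U_1(y)^s$ for all $h,y\in\cX$,
then $\int U\,d\gamma\ge(\int U_0\,d\gamma)^{1-s}(\int U_1\,d\gamma)^s$.
\item[(G3)] (Brascamp--Lieb.) If $\gamma_K$ is $\gamma$ conditioned on a closed
convex set $K$ of positive measure, then
$\operatorname{Var}_{\gamma_K}(f)\le\int\sup_{\|v\|_H\le1}|\partial_vf|^2d\gamma_K$
for the cylinder functions $f$ defined below.
\item[(G4)] We have $-\log\gamma(\|h-1\|_\infty\le\sigma/2)\lesssim\sigma^{-2}$
for $\sigma\in(0,1]$, and $\exp(c\|h\|_\infty^2)$ is integrable for some $c>0$.
Almost surely, $h$ attains its minimum at a single point $x^*=x^*(h)$. The law of
$\min h$ has no atoms.
\end{itemize}

A cylinder function has the form
$f(h)=\Phi(\int_\cO hp_1\,dx,\dots,\int_\cO hp_k\,dx)$ with $p_i\in H^1(\cO)$ and
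$\Phi\in C^1_b(\R^k)$. We put $Df:=\sum_i\partial_i\Phi\,p_i$ and
\[
 \cE(f):=\int_{\cM}\int_\cO m(h)\,|(Df)_x|^2\,dx\,d\mu .
\]
For a mean-free function $v$, we call $j_v(x):=\int_0^xv$ its flux. Then
\begin{equation}\label{eq:flux}
 \partial_vf=-\int_\cO j_v\,(Df)_x\,dx .
\end{equation}

By \cite[Theorem~I]{GOS}, (H1) and (H2) imply that $\cE$ is closable on
$L^2(\mu)$, and that its closure is associated with a $\mu$-reversible diffusion
process with continuous paths in $\cP$. We denote the closure by
$(\cE,D(\cE))$, the semigroup by $(P_t)_{t\geq0}$, and the law on
$C([0,\infty);\cP)$ of the stationary process by $\PP_\mu$.

\section{Solution concept and main results}\label{sec:main}

If $\nu_0=F_0\mu$ is a probability measure, the solution to \eqref{eq:stfe} with
initial law $\nu_0$ is the process with law
$\PP_{\nu_0}:=F_0(u(0))\,\PP_\mu$. At time $t$, it has the density
$F_t:=P_tF_0$ with respect to $\mu$. Droplets form a $\mu$-null set, so they
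require an extension of this concept.

\begin{definition}\label{def:sol}
A continuous $\cP$-valued process $(u(t))_{t>0}$ is a solution to
\eqref{eq:stfe} on $(0,\infty)$ if, for each $s>0$, the law $\nu_s$ of $u(s)$ is
absolutely continuous with respect to $\mu$ and $(u(s+t))_{t\ge0}$ has the law
$\PP_{\nu_s}$. It has the initial datum $u_0\in\cP$ if $u(t)\to u_0$ almost surely
as $t\downarrow0$.
\end{definition}

\begin{theorem}\label{thm:1}
Let (H1) and (H2) be satisfied.
\begin{itemize}
\item[i)] We have $\operatorname{Var}_\mu(f)\le C\,\cE(f)$ for all $f\in D(\cE)$.
\item[ii)] Let $n<10/3$ and $\beta>2/(a-2)$. Then, for every initial law
$\nu_0=F_0\mu$,
\begin{equation}\label{eq:ultra}
 \|F_t\|_{L^\infty(\mu)}\le\exp(Ct^{-\beta})\ \text{ for }0<t\le1,\qquad
 \|F_t-1\|_{L^\infty(\mu)}\le Ce^{-t/C}\ \text{ for }t\ge1 .
\end{equation}
Moreover, $\int f^2\log f^2\,d\mu\le C\,\cE(f)$ for all $f\in D(\cE)$ with
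$\|f\|_{L^2(\mu)}=1$.
\item[iii)] Under the assumptions of ii), for $0<t\le1$ and $0<\delta\le1/2$,
\begin{equation}\label{eq:wet}
 \frac1t\int_t^{2t}\PP_{\nu_0}\Big(\min_{[0,1]}u(s)<\delta\Big)\,ds
 \le C\,t^{-(1+\beta)/2}\,\delta^{a/6}\log(1/\delta).
\end{equation}
\end{itemize}
The constant $C$ depends only on $n$, $c_0$, and, in ii) and iii), on $\beta$.
\end{theorem}

For $n\le3$, the condition on $\beta$ is $\beta>2/(4-n)$. With $n=3$ and $c_0=1$,
the theorem applies to $m(s)=s^3+bs^2$ uniformly in $b\ge0$. It then gives
\eqref{eq:intro}. By \eqref{eq:wet}, at a typical time of order $t\ll1$ the film
is thicker than $t^{3+\varepsilon}$ everywhere, with high probability.

\begin{theorem}\label{thm:2}
Let (H1) and (H2) be satisfied with $n<10/3$. Let $\nu^k\ll\mu$, $k\in\mathbb N$,
be arbitrary initial laws.
\begin{itemize}
\item[i)] The laws $\PP_{\nu^k}$ are tight on $C((0,\infty);\cP)$. Every limit
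point is a solution on $(0,\infty)$ whose densities satisfy \eqref{eq:ultra}. For
each $t>0$, its profile $u(t)$ is almost surely continuous and strictly positive
on $[0,1]$.
\item[ii)] If $n+\bar n<3$, the laws are tight on $C([0,\infty);\cP)$.
Consequently, for every $u_0\in\cP$ there is a solution with initial datum $u_0$
which has the properties in i).
\end{itemize}
\end{theorem}

Part ii) covers $m(s)=s^n$ for $0\le n<3/2$, in particular Hele-Shaw flow, and
all $n<2$ if $m$ grows at most linearly. If $u_0$ has compact support in $\cO$,
it shows that the speed of propagation is infinite.

\begin{remark}
Some questions remain open. For $n+\bar n\ge3$, and so for $n=3$, we prove that
all limits of approximate droplets are wet at positive times, but not that they
attain the droplet as $t\downarrow0$. We do not claim that the solution in
Theorem~\ref{thm:2}~ii) is unique. The heuristics of the introduction suggest
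that the exponent $2/(4-n)$ is optimal and that ultracontractivity holds exactly
for $n<4$; we prove neither. Finally, we do not track the dependence of the
constants on the temperature.
\end{remark}

\section{A-priori estimates in terms of the dissipation}\label{sec:apriori}

In this section, $f$ is a cylinder function with $\|f\|_{L^2(\mu)}=1$, and
$\lambda\ge1+\cE(f)$. We put $\nu:=f^2\mu$ and $F:=f^2/Z$, so that
$\nu=F\one_\cM\gamma$. The parameter $\sigma$ stands for the expected thickness
of the precursor film. It is always smaller than a constant
$\sigma_0=\sigma_0(n,c_0)$. We set
\[
 L:=\log(1/\sigma),\qquad\delta:=\sigma^3,\qquad
 \chi(h):=\cl(\delta^{-1}\min h),\qquad G:=\chi F .
\]
The function $G$ is bounded and Lipschitz on $\cX$, and it vanishes unless $h>0$.
The measure $\nu_\delta:=G\gamma$ is dominated by $\nu$ and agrees with $\nu$ on
$\{\min h\ge\delta\}$. We introduce
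\begin{gather*}
 \kappa(h):=\delta^{-1}F(h)\one_{\{0<\min h<\delta\}},\qquad
 R(h):=\int_\cO\frac{dx}{m(h)},\\
 P:=1+\int\chi\,\|(DF)_x\|_{L^1(\cO)}\,d\gamma<\infty,\qquad
 Q:=\int\chi^2FR\,d\gamma .
\end{gather*}
One may think of $\kappa$ as a contact force, of $P$ as a pressure, and of $R$ as
a resistance. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:PQ}
 P\le1+2\sqrt{\lambda Q}.
\end{equation}

By (G4), for $\gamma$-almost every $h$ and all mean-free $v\in C([0,1])$,
\begin{equation}\label{eq:dG}
 \partial_vG=\chi\,\partial_vF+\kappa\,v(x^*).
\end{equation}
For a bounded set $B\subset\cX$ and a function $\Psi$ on $\cX$, let
\[
 \partial_B\Psi(h):=\limsup_{t\downarrow0}\ \sup_{y\in B}
 \frac{\Psi(h+t(h-y))-\Psi(h)}t .
\]
Let $\zeta\ge0$ be a bounded Lipschitz function of finitely many continuous
linear functionals which is differentiable $\gamma$-almost everywhere. Then
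\begin{equation}\label{eq:dB}
 \partial_B(\zeta G)\le\sup_{y\in B}\partial_{h-y}(\zeta G)
 \qquad\gamma\text{-almost everywhere}.
\end{equation}
Indeed, $\zeta F$ is Fr\'echet differentiable almost everywhere, and the
one-sided bound $\min(h+tv)\le\min h+tv(x^*)$ holds for all $v$.

\subsection{Contact force and resistance}

\begin{lemma}\label{lem:contact}
We have $\delta^{-1}\nu(\min h<\delta)=\int\kappa\,d\gamma\lesssim P$.
\end{lemma}

\begin{proof}
Let $B:=\{y\in\cX:\|y-1\|_\infty\le1/2\}$. If $h\in\cM$ and $y\in B$, then
$|j_{h-y}|\le1$, as both profiles are nonnegative and have unit mass. If moreover
$\min h<\delta\le1/4$, then $(h-y)(x^*)\le-1/4$. So \eqref{eq:flux},
\eqref{eq:dG}, and \eqref{eq:dB} yield
\[
 \partial_BG\le\chi\|(DF)_x\|_{L^1}-\kappa/4 .
\]
The claim follows from Lemma~\ref{lem:PL} and $G\log G\ge-1$.
\end{proof}

Conversely, a film cannot be thin on a large set without exerting a force on the
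substrate.

\begin{lemma}\label{lem:thin}
For $0<\eta\le\sigma_0$, we have
\[
 \int|\{x:h(x)<\eta\}|\,d\nu_\delta\lesssim\eta^3\log(1/\eta)\,P .
\]
\end{lemma}

\begin{proof}
Let $\rho:=96\eta^2\log(1/\eta)\le1/4$. Fix $x\in\cO$, and set
\[
 e:=(1-|\cdot-x|/\rho)_+,\qquad \bar e:=\int_\cO e\le\rho,\qquad
 v:=\frac{e-\bar e}{1-\bar e}\in H .
\]
Then $v(x)=1$, $|v|\le2(e+\rho)$, $|j_v|\le2\rho$, and
$s^2:=\|v\|_H^{-2}\ge\rho/4$. Decompose $h$ as in (G1). Given $h^\perp$, the
value $h(x)=h^\perp(x)+\xi$ is Gaussian with variance $s^2$. As a function of
this value, $G$ vanishes on $(-\infty,0]$. We apply Lemma~\ref{lem:1d}, note that
$\exp(-s^2/(8\eta^2))\le\eta^3$, and integrate over $h^\perp$. Together with
\eqref{eq:dG} and Lemma~\ref{lem:contact}, this gives
\[
 \nu_\delta(h(x)<\eta)\lesssim\eta\int|\partial_vG|\,d\gamma+\eta^3
 \lesssim\eta\rho P+\eta\int\kappa\,\Big(1-\frac{|x^*-x|}\rho\Big)_+d\gamma+\eta^3 .
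\]
Now integrate over $x$ and use Lemma~\ref{lem:contact} once more.
\end{proof}

\begin{proposition}\label{prop:hardy}
We have
\begin{equation}\label{eq:hardy}
 \nu(\min h<\sigma^3)\lesssim\lambda^{1/2}\sigma^{a/2}L .
\end{equation}
If $\lambda=\sigma^{-a}L^{-4}$, then in addition
$P+\sqrt{\lambda Q}\lesssim\sigma^{-3}$.
\end{proposition}

\begin{proof}
For each $x$, we have $\chi(h)\le\min\{1,h(x)/\delta\}$. We split the set
$\{h<\sigma\}$ according to the dyadic levels $\eta=2^{-k}\sigma$, $k\geq0$. By
(H1) and Lemma~\ref{lem:thin},
\[
 Q=\int\chi R\,d\nu_\delta
 \lesssim\sigma^{-n}+P\sum_\eta\min\{1,\eta/\delta\}\,\eta^{3-n}\log(1/\eta)
 \lesssim\sigma^{-n}+L^2\max\{\sigma^{3-n},\delta^{3-n}\}P .
\]
The sum over $\eta<\delta$ converges because $n<4$. By \eqref{eq:a}, the maximum
equals $\sigma^{a-3}$, and $\sigma^{-n}\le\sigma^{a-6}$. Thus
\begin{equation}\label{eq:Q}
 Q\lesssim L^2\sigma^{a-6}(1+\sigma^3P).
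\end{equation}
Put $\Lambda:=\lambda\sigma^aL^2\ge\sigma^6$. From \eqref{eq:PQ} and \eqref{eq:Q},
we infer $\sigma^3P\lesssim\Lambda^{1/2}(1+\sigma^3P)^{1/2}$. Hence
$\sigma^3P\lesssim\Lambda^{1/2}$ if $\Lambda\le1$. In this case,
\eqref{eq:hardy} follows from Lemma~\ref{lem:contact}; for $\Lambda>1$, it is
trivial. If $\lambda=\sigma^{-a}L^{-4}$, then $\Lambda=L^{-2}$, and the last
assertion follows from \eqref{eq:Q}.
\end{proof}

In Subsections~\ref{ss:slopes} and \ref{ss:entropy}, we assume
\begin{equation}\label{eq:standing}
 1+\cE(f)\le\lambda=\sigma^{-a}L^{-4}.
\end{equation}
In particular, $\nu(\min h<\delta)\lesssim1/L$.

\subsection{Estimates for discrete slopes}\label{ss:slopes}

The next lemma excludes many events at once. Each event has to come with a
direction in which the surface-tension energy can be lowered by a cheap flux,
without pressing the film against the substrate. The number of events enters only
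through its logarithm.

\begin{lemma}\label{lem:test}
Let $V_1,\dots,V_K\in H$ be such that the functionals $\langle\cdot,V_i\rangle$
are continuous on $\cX$. Let $g_1,\dots,g_K:\cX\to[0,1]$ be Lipschitz, with
$|g_k(h+tV_i)-g_k(h)|\le\varepsilon|t|$ for all $i,k,h,t$. Assume that there are
$A,A'\ge0$ such that, whenever $h>0$ and $g_i(h)>0$,
\[
 \langle h,V_i\rangle\ge1,\qquad V_i\le A\ \text{ on }\{h<\delta\},\qquad
 \int_\cO\frac{j_{V_i}^2}{m(h)}\,dx\le A^2R(h)+(A')^2 .
\]
Then
$\nu_\delta(\max_ig_i=1)\lesssim\varepsilon\log(K+2)+A\sigma^{-3}+\lambda^{1/2}A'$.
\end{lemma}

\begin{proof}
Let $q:=2+\log K$, $S:=\sum_kg_k^q$, and $\omega_i:=g_i^q/(1+S)$. Then
$\sum_i\omega_i\le1$, and $\sum_i\omega_i\ge1/2$ where $\max_ig_i=1$. By
H\"older's inequality, almost everywhere,
\[
 \sum_i|\partial_{V_i}\omega_i|\le2q\varepsilon\,\frac{\sum_kg_k^{q-1}}{1+S}
 \le2q\varepsilon K^{1/q}\frac{S^{1-1/q}}{1+S}\le6q\varepsilon .
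\]
We apply (G1) to $\omega_iG$ in the direction $V_i$ and sum over $i$. With
\eqref{eq:dG}, we get
\begin{align*}
 \tfrac12\nu_\delta(\max_ig_i=1)
 &\le\sum_i\int\omega_iG\,\langle h,V_i\rangle\,d\gamma\\
 &=\sum_i\int\big(G\,\partial_{V_i}\omega_i+\omega_i\kappa\,V_i(x^*)
 +\omega_i\chi\,\partial_{V_i}F\big)\,d\gamma\\
 &\le6q\varepsilon+A\int\kappa\,d\gamma+2\lambda^{1/2}\big(A^2Q+(A')^2\big)^{1/2}.
\end{align*}
For the last term, we used \eqref{eq:flux} and the Cauchy--Schwarz inequality.
Lemma~\ref{lem:contact} and Proposition~\ref{prop:hardy} give the result.
\end{proof}

We now introduce the discretization. Let $\rho\le1/4$ be a dyadic mesh size, and
put $N:=1/\rho$, $x_k:=k\rho$, and $J_k:=[x_{k-1},x_k]$. We extend $h$ by even
reflection at $0$ and $1$, and we write $\hb_k$ for its mean value over $J_k$.
The discrete slopes are
\[
 s_k=s_k(h):=(\hb_{k+1}-\hb_k)/\rho,\qquad 0\le k\le N,
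 \qquad\text{so that }s_0=s_N=0 .
\]
For $1\le k\le N-1$, let $e_k$ be the linear finite element which equals one at
$x_k$ and zero at the other nodes. Set
\[
 \psi_k(x):=\frac1\rho\int_0^xe_k,\qquad\psi_0:=1,\qquad\psi_N:=0,\qquad
 v_k:=\psi_k-(1-x_k)\in H .
\]
An integration by parts shows that, for $0\le k,l\le N$,
\begin{equation}\label{eq:vk}
 \langle h,v_k\rangle=s_k(h),\qquad|\langle v_l,v_k\rangle|\le1/\rho .
\end{equation}
The functions $b_k:=\psi_{k-1}-\psi_k$, $1\le k\le N$, are nonnegative and sum to
one. Each $b_k$ has integral $\rho$ and is supported in
$J_{k-1}\cup J_k\cup J_{k+1}$.

From now on, $r$ denotes the dyadic number with $\sigma^2/2<r\le\sigma^2$. Our
first application of Lemma~\ref{lem:test} shows that the film has no narrow dips.

\begin{lemma}\label{lem:dips}
There is a set $\Omega_1\subset\cM$ with
$\nu_\delta(\cM\setminus\Omega_1)\lesssim L^{-2}$ such that, for $h\in\Omega_1$
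and on the mesh $r$,
\begin{equation}\label{eq:dips}
 h(x)\ge\tfrac18\hb_k-CL^2\sigma\qquad\text{whenever }\dist(x,J_k)\le2r .
\end{equation}
\end{lemma}

\begin{proof}
For a dyadic mesh size $\rho\le r$, let $t_\rho:=\rho^{1/2}\log^2(1/\rho)$ and
$d_k:=\hb_{k+1}-2\hb_k+\hb_{k-1}$. For $1\le k\le N$, we choose
\[
 g_k:=\cl(2d_k/t_\rho-1),\qquad
 V_k:=\frac{2\rho}{t_\rho}(v_k-v_{k-1})=\frac{2\rho}{t_\rho}(\rho-b_k).
\]
By \eqref{eq:vk}, $\langle h,V_k\rangle=2d_k/t_\rho$. Both $V_k$ and $|j_{V_k}|$
are at most $2\rho^2/t_\rho$. So Lemma~\ref{lem:test} applies with
$\varepsilon=16\rho/t_\rho^2$, $A=2\rho^2/t_\rho$, and $A'=0$. It gives
\[
 \nu_\delta(\max_kd_k\ge t_\rho)
 \lesssim\log^{-3}(1/\rho)+\rho^{3/2}\sigma^{-3}\log^{-2}(1/\rho).
\]
The sum over all dyadic $\rho\le r$ is $\lesssim L^{-2}$. Let $\Omega_1$ be the
set of $h\in\cM$ with $d_k\le t_\rho$ for all these $\rho$ and all $k$. By
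reflection, this inequality then holds for all $k\in\mathbb Z$.

Let $h\in\Omega_1$. Consider four consecutive cells of mesh size $\rho<r$ which
make up two cells of mesh size $2\rho$, and let $y_1,\dots,y_4$ be the mean
values of $h$ on them. Then
\[
 \frac14\cdot\frac{y_1+y_2}2+\frac34\cdot\frac{y_3+y_4}2-y_3
 =\frac{(y_1-2y_2+y_3)+3(y_2-2y_3+y_4)}8\le\frac{t_\rho}2 ,
\]
and symmetrically for $y_2$. Hence each cell of size $\rho$ meets a cell of size
$2\rho$ whose mean value exceeds its own by at most $t_\rho/2$. We iterate this,
starting from arbitrarily small cells which contain $x$. Since
$\sum_{\rho<r}t_\rho\lesssim L^2\sigma$, we obtain on the mesh $r$
\[
 h(x)\ge\min\{\hb_l:\dist(x,J_l)<r\}-CL^2\sigma .
\]
The indices $l$ which occur here satisfy $|l-k|\le3$. Finally, $d_{l}\le t_r$ and
$h\ge0$ imply $\hb_l\ge\frac12\hb_{l\pm1}-\frac12t_r$. Three applications of this
inequality give \eqref{eq:dips}.
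\end{proof}

For the rest of the section, we use the mesh $r$, and we set
\[
 \cN(h):=\Big(r\sum_{k=1}^{N-1}s_k(h)^2\Big)^{1/2}.
\]
The idea of the next proof is that a steep ramp has to begin and to end. This
creates a third derivative at heights where the mobility is not small.

\begin{proposition}\label{prop:slopes}
There is a constant $C_1=C_1(n,c_0)\geq1$ such that
\[
 \nu_\delta\big(\cN>C_1L^3/\sigma\big)\lesssim1/L .
\]
\end{proposition}

\begin{proof}
By the symmetry $x\mapsto1-x$ of the argument, it suffices to estimate the
contribution of the positive slopes. On $\cM$, we have $s_k\le r^{-2}$. Let
$\theta_0:=L^3/\sigma$, and let $\theta$ run through the numbers
$2^q\theta_0\le r^{-2}$, $q=0,1,\dots$. There are $\lesssim L$ of them. Put
$Y_\theta:=(\theta^2\sigma^a)^{1/3}$.

\emph{Step 1: Short ramps are unlikely.}
Fix $\theta$. Consider all triples $0\le i<k<l\le N$ with $(l-i)r\le Y_\theta$.
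For such a triple, let $\alpha:=(l-k)/(l-i)$, so that
$x_k=\alpha x_i+(1-\alpha)x_l$. We define
\[
 V:=v_k-\alpha v_i-(1-\alpha)v_l=\psi_k-\alpha\psi_i-(1-\alpha)\psi_l,\qquad
 I:=[x_{i-1},x_{l+1}]\cap[0,1].
\]
Then $|V|\le1$, both $V$ and $j_V$ vanish outside $I$, and
$|j_V(x)|\le x-x_{i-2}$ on $I$. Let
\[
 M(h):=\min_{x\in I}\frac{h(x)}{x-x_{i-2}},\qquad
 g:=\min\Big\{\cl\Big(\frac{4\langle h,V\rangle}\theta-1\Big),\
 \cl\Big(\frac{200M(h)}\theta-1\Big)\Big\}.
\]
We apply Lemma~\ref{lem:test} to these functions $g$ and to the directions
$4V/\theta$. There are at most $(N+1)^3$ triples. By \eqref{eq:vk} and
$x-x_{i-2}\ge r$, we may take $\varepsilon\lesssim(\theta^2r)^{-1}\lesssim L^{-6}$.

If $g(h)>0$, then $\langle h,4V/\theta\rangle\ge1$ and
$h(x)\ge\theta(x-x_{i-2})/200>\delta$ on $I$. So we may take $A=0$. Let
$n':=\max\{n,3\}$. Since $1/m(s)\lesssim1+s^{-n'}$,
\begin{align*}
 \frac{16}{\theta^2}\int_\cO\frac{j_V^2}{m(h)}\,dx
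 &\lesssim\theta^{-2}\int_r^{(l-i+3)r}y^2\big(1+(\theta y)^{-n'}\big)\,dy\\
 &\lesssim\theta^{-2}Y_\theta^3+L\theta^{-2-n'}r^{3-n'}
 \lesssim\sigma^a+L\sigma^{8-n'}\lesssim\sigma^a .
\end{align*}
Here we used $\theta\ge1/\sigma$ and $8-n'>a$. By \eqref{eq:standing}, we may
therefore take $\lambda^{1/2}A'\lesssim L^{-2}$. Summing over $\theta$, we find a
set $\Omega_2\subset\Omega_1$ with
$\nu_\delta(\cM\setminus\Omega_2)\lesssim1/L$ on which $g<1$ for all $\theta$ and
all the triples above.

\emph{Step 2: On $\Omega_2$, steep ramps are long.}
Let $h\in\Omega_2$ and $s_k\ge\theta$. Let $i<k$ and $l>k$ be the indices nearest
to $k$ with $s_i\le\theta/2$ and $s_l\le\theta/2$. They exist because
$s_0=s_N=0$. We call $(i,l)$ a ramp and $Y:=(l-i)r$ its length. Define $V$, $I$,
and $M$ as above. Then $\langle h,V\rangle\ge\theta/2$, and
\begin{equation}\label{eq:ramp}
 \hb_q\ge(q-i-1)\,r\theta/2\qquad\text{for }i+2\le q\le l .
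\end{equation}
For each $x\in I$, there is such a $q$ with $\dist(x,J_q)\le2r$ and
$5(q-i-1)r\ge x-x_{i-2}$. Hence \eqref{eq:dips} gives
$h(x)\ge\theta(x-x_{i-2})/80-CL^2\sigma$. As $\theta r\ge L^3\sigma/2$, we get
$M(h)\ge\theta/100$. If $Y\le Y_\theta$, this would mean $g(h)=1$. Therefore
$Y>Y_\theta$.

\emph{Step 3: Long ramps carry mass.}
By \eqref{eq:ramp}, the cells $J_{i+2},\dots,J_l$ carry at least the mass
$\theta Y^2/8$. For fixed $\theta$, different ramps use different cells. As the
total mass is one, $\sum Y^2\le8/\theta$, where the sum runs over the ramps. Thus
\[
 r\,\#\{k:s_k\ge\theta\}\le\sum Y\le\frac8{\theta Y_\theta}.
\]
Moreover, there is no ramp unless $\theta Y_\theta^2\le8$, which requires
$\theta\lesssim\sigma^{-2a/7}$. We conclude that
\[
 r\sum_k(s_k)_+^2\lesssim\theta_0^2
 +\sum_{\theta\lesssim\sigma^{-2a/7}}\theta^{1/3}\sigma^{-a/3}
 \lesssim\theta_0^2+\sigma^{-3a/7}\lesssim L^6\sigma^{-2},
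\]
because $a\le14/3$.
\end{proof}

\subsection{The entropy-dissipation inequality}\label{ss:entropy}

Let $N_0:=C_1L^3/\sigma$ and $\zeta:=\cl(2-\cN/N_0)$.

\begin{lemma}\label{lem:entropy}
We have $\int\zeta G\log_+(\zeta G)\,d\gamma\lesssim L^6\sigma^{-2}$.
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:PL} with $B:=\{y\in\cX:\|y-1\|_\infty\le\sigma/2\}$. By
(G4), $-\log\gamma(B)\lesssim\sigma^{-2}$. In view of \eqref{eq:dB}, it remains
to bound the integral of $\sup_{y\in B}\partial_{h-y}(\zeta G)$. Only profiles
$h\in\cM$ with $\cN(h)\le2N_0$ contribute. For these, we have
$\max_k\hb_k\le1+\cN(h)\lesssim N_0$.

We compare $h$ with a smoothed and lifted profile. Let
\[
 w:=\sum_{k=1}^N\hb_kb_k=1+r\sum_{k=1}^{N-1}s_kv_k,\qquad
 z:=y+(1-\sigma)(w-1).
\]
Then $0\le w\lesssim N_0$ and $z\ge\sigma/2$, and both have unit mass. By
linearity in the direction,
\begin{equation}\label{eq:split}
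 \partial_{h-y}(\zeta G)=\partial_{h-z}(\zeta G)
 +(1-\sigma)\,r\sum_ks_k\,\partial_{v_k}(\zeta G).
\end{equation}
The last term does not depend on $y$. By (G1) and \eqref{eq:vk},
\[
 r\sum_k\int s_k\,\partial_{v_k}(\zeta G)\,d\gamma
 =r\sum_k\int\zeta G\,\big(s_k^2-\|v_k\|_H^2\big)\,d\gamma\le4N_0^2 .
\]
For the first term in \eqref{eq:split}, formula \eqref{eq:dG} gives
\[
 \partial_{h-z}(\zeta G)=\zeta\kappa\,(h-z)(x^*)+G\,\partial_{h-z}\zeta
 +\zeta\chi\,\partial_{h-z}F .
\]
The contact term is nonpositive, since $\delta<\sigma/2$. Next,
$\cN(z)\lesssim\|z\|_\infty/r\lesssim N_0/r$, so that
\[
 |\partial_{h-z}\zeta|\le\big(\cN(h)+\cN(z)\big)/N_0\lesssim\sigma^{-2}.
\]
Finally, $h-z=(h-w)+\sigma(w-1)-(y-1)$. The function $h-w$ is the sum of the
mean-free functions $h\one_{J_k}-\hb_kb_k$, each supported in three cells. Hence
\[
 |j_{h-z}|\lesssim r\max_k\hb_k+\sigma\lesssim L^3\sigma .
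\]
By \eqref{eq:flux} and Proposition~\ref{prop:hardy}, the corresponding integral
is $\lesssim L^3\sigma P\lesssim L^3\sigma^{-2}$. These bounds are uniform in
$y$. Lemma~\ref{lem:PL} and $t\log_+t\le t\log t+1$ finish the proof.
\end{proof}

The following Nash-type inequality is the form in which we use the relation
between entropy and dissipation. It no longer presupposes \eqref{eq:standing}.

\begin{proposition}\label{prop:nash}
For each $\vartheta>2/a$, there is a constant $C=C(n,c_0,\vartheta)$ such that
\begin{equation}\label{eq:nash}
 \log\frac{\|f\|_{L^2(\mu)}}{\|f\|_{L^1(\mu)}}
 \le C\bigg(1+\frac{\cE(f)}{\|f\|_{L^2(\mu)}^2}\bigg)^{\vartheta}
 \qquad\text{for all }f\in D(\cE)\setminus\{0\}.
\end{equation}
\end{proposition}

\begin{proof}
By density and homogeneity, we may assume that $f$ is a cylinder function with
$\|f\|_{L^2(\mu)}=1$. Fix $\vartheta'\in(2/a,\vartheta)$ and let
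$\sigma:=\sigma_1(1+\cE(f))^{-\vartheta'/2}$. If $\sigma_1$ is small in terms of
$n$, $c_0$, and $\vartheta'$, then \eqref{eq:standing} holds. By
Propositions~\ref{prop:hardy} and \ref{prop:slopes}, the set
$E:=\{\min h\ge\delta,\ \cN\le N_0\}$ then satisfies $\nu(E)\ge1/2$.

On $E$, we have $\zeta G=F\ge f^2$. So Lemma~\ref{lem:entropy} and Markov's
inequality show that $|f|\le\exp(CL^6\sigma^{-2})$ on a set of $\nu$-measure at
least $1/4$. Therefore
\[
 \|f\|_{L^1(\mu)}=\int|f|^{-1}d\nu\ge\tfrac14\exp(-CL^6\sigma^{-2}).
\]
It remains to note that $L^6\sigma^{-2}\le C(1+\cE(f))^\vartheta$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Spectral gap, ultracontractivity, and wetting}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
In this proof, norms refer to $\mu$. By homogeneity and density,
\eqref{eq:hardy} implies
\begin{equation}\label{eq:hardy2}
 \int_{\{\min h<\delta\}}f^2\,d\mu
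 \lesssim\delta^{a/6}\log(1/\delta)\,\|f\|_2\big(\|f\|_2^2+\cE(f)\big)^{1/2}
\end{equation}
for $f\in D(\cE)$ and $\delta\le\sigma_0^3$. For the remaining $\delta\le1/2$,
this is trivial.

Ad i): Fix $\delta=\delta(n,c_0)$ so small that the left-hand side of
\eqref{eq:hardy2} is at most $\frac12(\|f\|_2^2+\cE(f))$ for all $f$. Let $f$ be
a cylinder function, and let $c$ be its $\mu$-mean over the convex set
$K:=\{\min h\ge\delta\}$. If $\|v\|_H\le1$, then $|j_v|\le1$. Hence (G3),
\eqref{eq:flux}, and (H1) give
\[
 \int_K(f-c)^2d\mu\le\int_K\|(Df)_x\|_{L^2(\cO)}^2\,d\mu
 \le c_0^{-1}\delta^{-n}\cE(f).
\]
We add \eqref{eq:hardy2} for $f-c$ and absorb $\frac12\|f-c\|_2^2$. This proves
i).

Ad ii): The condition $n<10/3$ is equivalent to $a>2$. The number
$\vartheta:=\beta/(1+\beta)$ lies in $(2/a,1)$. Let $f\in L^2(\mu)$ be
nonnegative with $\|f\|_1=1$, and put $y(t):=\log\|P_tf\|_2^2\ge0$. Since
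$\|P_tf\|_1=1$, inequality \eqref{eq:nash} yields
\[
 y'(t)=-\frac{2\,\cE(P_tf)}{\|P_tf\|_2^2}\le2-c\,y(t)^{1/\vartheta}
 \qquad\text{for }t>0 .
\]
As $1/\vartheta=1+1/\beta$, we get $y(t)\le C(1+t^{-\beta})$ regardless of
$y(0)$. This bounds $\|P_t\|_{L^1\to L^2}$. By symmetry,
$\|P_t\|_{L^1\to L^\infty}\le\|P_{t/2}\|_{L^1\to L^2}^2$, which is the first
estimate in \eqref{eq:ultra}. For $t\ge1$, i) gives
\[
 \|F_t-1\|_\infty\le\|P_{1/3}\|_{L^2\to L^\infty}\,e^{-(t-2/3)/C}\,
 \|F_{1/3}-1\|_2\le C'e^{-t/C}.
\]
Finally, a bound for $\|P_1\|_{L^2\to L^4}$ implies a defective logarithmic
Sobolev inequality, and the Poincar\'e inequality removes the defect, see
\cite[Chapter~5]{BGL}. The resulting constant depends only on these two bounds.

Ad iii): For $s>0$, the density $F_s$ is bounded and lies in the domain of the
generator. For $\varepsilon\in(0,1)$, the chain rule gives
\[
 \frac d{ds}\int(F_s+\varepsilon)\log(F_s+\varepsilon)\,d\mu
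 =-4\,\cE\big(\sqrt{F_s+\varepsilon}\big).
\]
By \eqref{eq:ultra}, it follows that
$\int_t^{2t}\cE(\sqrt{F_s+\varepsilon})\,ds\le Ct^{-\beta}$. We insert
$f=\sqrt{F_s+\varepsilon}$ into \eqref{eq:hardy2} and average over $s\in(t,2t)$.
Jensen's inequality gives \eqref{eq:wet}.
\end{proof}

\subsection{Passage to arbitrary initial data}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Ad i): Fix $s>0$, and let $F^k_s$ be the density at time $s$ which belongs to
$\nu^k$. Under $\PP_{\nu^k}$, the shifted path $u(s+\cdot)$ has the law
$F^k_s(u(0))\,\PP_\mu$. By \eqref{eq:ultra}, these laws are dominated by a fixed
multiple of $\PP_\mu$, so they are tight. As $s$ is arbitrary, this is tightness
on $C((0,\infty);\cP)$.

Consider a convergent subsequence. Along a further subsequence, $F^k_s$ converges
weakly-$*$ in $L^\infty(\mu)$ to a probability density $F_s$ which satisfies
\eqref{eq:ultra}. In the limit, $u(s+\cdot)$ therefore has the law
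$F_s(u(0))\,\PP_\mu$, as required in Definition~\ref{def:sol}. By (G4),
$\mu$-almost every profile is continuous and strictly positive.

Ad ii): The assumption $n+\bar n<3$ implies $n<2$ and $\bar n<2$. It allows us to
choose $\beta'>\beta>2/(4-n)$ such that
\[
 \alpha:=\tfrac12-\tfrac14\beta'(\bar n+1)>0 .
\]
Fix $\varphi\in C^\infty([0,1])$ and let $X_s:=\int_\cO\varphi\,u(s)$. Constants
may now also depend on $\varphi$, $\beta$, $\beta'$, and the data in (H2).

We first work under $\PP_\mu$, on an interval $[0,t]$ with $t\le1$. The
Lyons--Zheng decomposition (\cite{LZ}, \cite[Section~5.7]{FOT}) states that
\[
 X_s-X_0=\tfrac12M_s-\tfrac12(\hat M_t-\hat M_{t-s}).
\]
Here $M$ and $\hat M$ are continuous martingales starting at zero, in the forward
and in the time-reversed filtration, respectively. Their quadratic variations at
time $t$ both equal
\[
 q_t:=2\int_0^t\int_\cO m(u)\varphi_x^2\,dx\,ds
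 \le C\int_0^t(1+\|u(s)\|_\infty)^{\bar n-1}ds .
\]
For the inequality, we used (H2) and the conservation of mass. By Jensen's
inequality, stationarity, and (G4),
\[
 \PP_\mu\Big(\frac1t\int_0^t(1+\|u(s)\|_\infty)^2ds>t^{-\beta'}\Big)
 \le C\exp(-ct^{-\beta'}).
\]
Outside this event, H\"older's inequality gives
$q_t\le Ct^{1-\beta'(\bar n-1)/2}=Ct^{2\alpha+\beta'}$. The exponential
martingale inequality then yields
\[
 \PP_\mu\Big(\sup_{0\le s\le t}|X_s-X_0|>2t^\alpha\Big)\le C\exp(-ct^{-\beta'}).
\]

By the Markov property and \eqref{eq:ultra}, it follows that, for every $k$,
\[
 \PP_{\nu^k}\Big(\sup_{t\le s\le2t}|X_s-X_t|>2t^\alpha\Big)
 \le C\exp\big(Ct^{-\beta}-ct^{-\beta'}\big).
\]
We sum this over the times $2^{-l}t$, $l\ge1$, and we use that paths are
continuous at zero under $\PP_{\nu^k}$. Since $\beta'>\beta$,
\[
 \sup_k\PP_{\nu^k}\Big(\sup_{0\le s\le t}|X_s-X_0|>Ct^\alpha\Big)\to0
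 \qquad\text{as }t\downarrow0 .
\]
The space $\cP$ is compact, and its topology is generated by countably many test
functions $\varphi$. Together with i), this proves tightness on
$C([0,\infty);\cP)$.

Finally, let $u_0\in\cP$. Each neighborhood of $u_0$ in $\cP$ contains a smooth,
strictly positive profile, and hence a small ball around it in $\cX$. So it has
positive $\mu$-measure. Let $\nu^k$ be $\mu$ conditioned on the ball of radius
$1/k$ around $u_0$, with respect to a metric of $\cP$. Under every limit point of
$\PP_{\nu^k}$, paths are continuous on $[0,\infty)$ and $u(0)=u_0$. By i), such a
limit point is the desired solution.
\end{proof}

\appendix
\section{Auxiliary results}

The first lemma is obtained by differentiating the Pr\'ekopa--Leindler
inequality, following the idea of \cite{BL}.

\begin{lemma}\label{lem:PL}
Let $\Psi\ge0$ be bounded and Lipschitz on $\cX$ with $\int\Psi\,d\gamma\le1$.
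Let $B\subset\cX$ be a bounded Borel set with $\gamma(B)>0$. Then
\[
 \int\Psi\log\Psi\,d\gamma\le-\log\gamma(B)+\int\partial_B\Psi\,d\gamma .
\]
\end{lemma}

\begin{proof}
We may assume that $\alpha:=\int\Psi\,d\gamma>0$. For $s\in(0,1/2)$, let
\[
 \Psi_s(z):=\sup_{y\in B}\Psi\Big(z+\frac s{1-s}(z-y)\Big).
\]
This function is bounded and continuous, and $\Psi_s((1-s)h+sy)\ge\Psi(h)$ for
$y\in B$. By (G2), $\int\Psi_s^{1-s}d\gamma\ge\alpha^{1-s}\gamma(B)^s$. Hence
\[
 \int\frac{\Psi_s^{1-s}-\Psi_s}s\,d\gamma+\int\frac{\Psi_s-\Psi}s\,d\gamma
 \ge\alpha\,\frac{(\gamma(B)/\alpha)^s-1}s .
\]
As $s\downarrow0$, we have $(t^{1-s}-t)/s\to-t\log t$ uniformly on bounded
subsets of $[0,\infty)$. So the first integral converges to
$-\int\Psi\log\Psi\,d\gamma$. The second integrand is bounded by
$C(1+\|z\|_\infty)$. By Fatou's lemma, the limit superior of its integral is at
most $\int\partial_B\Psi\,d\gamma$. The right-hand side converges to
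$\alpha\log(\gamma(B)/\alpha)\ge\log\gamma(B)$.
\end{proof}

\begin{lemma}\label{lem:1d}
Let $s\ge4\eta>0$, and let $p$ be the density of $N(y_0,s^2)$ for some
$y_0\in\R$. Let $g\ge0$ be bounded and Lipschitz on $\R$, with $g=0$ on
$(-\infty,0]$. Then
\[
 \int_0^\eta gp\,dy\le3\eta\int_\R|g'|p\,dy
 +\exp\Big(-\frac{s^2}{8\eta^2}\Big)\int_\R gp\,dy .
\]
\end{lemma}

\begin{proof}
Assume first that $y_0\le s^2/\eta$. For $0\le z\le y\le\eta$, we have
$p(y)/p(z)\le\exp(\eta(y_0)_+/s^2)\le3$. Thus
$g(y)p(y)\le3\int_0^\eta|g'|p\,dz$, and the claim follows.

Now let $y_0>s^2/\eta\ge4s$. Take $y\in[0,\eta]$ and $z\in[y_0-s,y_0]$, so that
$y\le z$. Since $p$ increases on $(-\infty,y_0]$,
\[
 g(y)p(y)\le\int_\R|g'|p+g(z)p(z)\,\frac{p(y)}{p(z)} .
\]
Moreover,
\[
 \frac{p(y)}{p(z)}\le\exp\Big(\frac12-\frac{(y_0-\eta)^2}{2s^2}\Big)
 \le2\exp\Big(-\frac{s^2}{8\eta^2}\Big).
\]
We average over $z$, integrate over $y$, and use $2\eta/s\le1$.
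\end{proof}

\end{document}
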